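\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,url,xspace}
\usepackage[left=3cm,right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\inv}{^{-1}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\sclass}{\mathscr{S}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A gap in the local growth of simple\\ locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a non-discrete, compactly generated, topologically simple, totally disconnected locally compact group. Its \textbf{local growth} $f(n)$ is the logarithm of the order of the group induced by a vertex stabiliser on the ball of radius $n$ in a Cayley--Abels graph. This function is linear for simple algebraic groups over local fields and exponential for automorphism groups of trees. We show that, up to logarithmic factors, nothing else occurs: either $f(n)=O(n\log n)$, or $\log f(n)\ge n/(\log n)^{1+\eps}$ for every $\eps>0$ and all large $n$. Derived lengths obey a matching dichotomy. The proofs rest on a quantitative form of the fact that $G$ has no non-trivial abelian locally normal subgroup.
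\end{abstract}

\section{Introduction}

The two classical families of simple totally disconnected locally compact (\tdlc) groups both come with a simplicity theorem of J.~Tits. One consists of algebraic groups over local fields \cite{Tits64}, and the other of automorphism groups of trees \cite{Tits70}. Near the identity they look very different. A compact open subgroup is filtered by congruence subgroups with quotients of bounded order in the first case, and is an iterated wreath product in the second.

Here we show that a rough form of this division runs through the whole class $\sclass$ of non-discrete, compactly generated, topologically simple \tdlc groups. A group $G\in\sclass$ has a \textbf{Cayley--Abels graph}: a connected, locally finite graph $X$ on which $G$ acts vertex-transitively with compact open stabilisers (see \cite{KM}). Let $U$ be the stabiliser of a vertex $o$, and let $U_n$ be the pointwise stabiliser of the ball of radius $n$ around $o$. We define the \textbf{local growth} of $G$ by
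\[ f(n)=\log|U:U_n|, \]
where $\log$ denotes the logarithm to base $2$. Up to linear rescaling of $n$ and additive constants, $f$ does not depend on $X$. It is easy to see that $f$ grows at least linearly and at most exponentially. The first extreme is attained by $\mathrm{PSL}_m(K)$ for a non-archimedean local field $K$, and the second by the simple group of type-preserving automorphisms of a regular tree.

\begin{thm}\label{thm:gap}
Let $G\in\sclass$. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item We have $f(n)=O(n\log n)$ and $1\le\liminf_n f(n)/n<\infty$.
\item For every $\eps>0$, we have $f(n)\ge 2^{\,n/(\log n)^{1+\eps}}$ for all sufficiently large $n$.
\end{enumerate}
\end{thm}

In particular no group in $\sclass$ has local growth $n^\alpha$ with $\alpha>1$, or $2^{n^\alpha}$ with $0<\alpha<1$. The following is immediate.

\begin{cor}
Let $G\in\sclass$ and $\alpha<1$. If $f(n)\le 2^{n^\alpha}$ for infinitely many $n$, then $f(n)=O(n\log n)$.
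\end{cor}

Simplicity is essential. Let $\Lambda$ be an infinite finitely generated group, and let $C_2^{\Lambda}\rtimes\Lambda$ act on the graph obtained by doubling each vertex of a Cayley graph of $\Lambda$. Then $f(n)+1$ is the growth function of $\Lambda$, which can be polynomial of any degree, or intermediate.

The known general restrictions on the compact open subgroups of a group in $\sclass$ are of a qualitative kind. Such a subgroup is not soluble, by a theorem of Willis \cite[Theorem~2.2]{Willis}. It has trivial centre, by Barnea--Ershov--Weigel \cite[Theorem~4.8]{BEW}. It has no non-trivial abelian normal subgroup, by Caprace--Reid--Willis \cite[Theorem~A]{CRW2}. Within these limits there is great variety: new examples have been built from commensurators of free pro-$p$ groups \cite{BELRVW}, and $\sclass$ has uncountably many local isomorphism classes \cite{Cetal}. We know of no earlier constraint on $f$ beyond the two easy bounds above.

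We deduce Theorem~\ref{thm:gap} from a result for one prime at a time. Given a Sylow pro-$p$ subgroup $P$ of $U$, we set
\[ d(n)=\log_p|P:P\cap U_n|. \]

\begin{thm}\label{thm:derived}
Let $G\in\sclass$ and let $P$ be an infinite Sylow pro-$p$ subgroup of $U$. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item We have $d(n)=O(n\log n)$. For every non-trivial closed normal subgroup $N$ of $P$, the derived length of $N/(N\cap U_n)$ lies between two positive multiples of $\log n$ for all large $n$.
\item For every $\eps>0$ and every non-trivial closed normal subgroup $N$ of $P$, both $\log d(n)$ and the derived length of $N/(N\cap U_n)$ are at least $n/(\log n)^{1+\eps}$ for all large $n$.
\end{enumerate}
\end{thm}

A transitive $p$-group of degree $p^a$ has derived length at most $a$, with equality for the iterated wreath product of cyclic groups of order $p$. In the second alternative this bound is nearly attained.

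\begin{cor}\label{cor:orbits}
Let $G\in\sclass$ satisfy Theorem~\ref{thm:gap}(ii). Then $U$ has a Sylow subgroup $P$ with the following property. For every $\eps>0$ and all large $n$, there is a $P$-orbit in the ball of radius $n$ on which $P$ acts with derived length at least $n/(\log n)^{1+\eps}$. This orbit has at least $2^{\,n/(\log n)^{1+\eps}}$ elements.
\end{cor}

This work was prompted by a problem that we do \emph{not} solve. In \cite{CRW-Tits}, Caprace, Reid and Willis introduced the Tits core of a \tdlc group, generated by the closures of all contraction groups. They asked whether it can be trivial in a non-compact, compactly generated group with no infinite discrete quotient. For $\sclass$ this is \cite[Question~3]{CRW2}; see also \cite[Problem~4.1]{Willis}. By \cite{Moller} and \cite{BW}, the Tits core is non-trivial as soon as the orbits $Ug^no$ grow exponentially for some $g\in G$. In case (ii), Corollary~\ref{cor:orbits} provides orbits of nearly exponential size, but not along the powers of one element. The problem remains open in both cases of Theorem~\ref{thm:gap}.

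Our main tool bounds how much closer to the identity a commutator subgroup can be than the group itself. The \textbf{depth} of an element or subgroup of $U$ is the supremum of those $n$ for which it lies in $U_n$.

\begin{thm}\label{thm:tool}
Let $G\in\sclass$, let $P$ be an infinite Sylow pro-$p$ subgroup of $U$, and let $\beta\ge1$. For all sufficiently large integers $A$ and $B$, the following hold whenever $N$ is a closed normal subgroup of $P$ of finite depth $\rho$ and $R\ge1$ is an integer.
\begin{enumerate}[(i)]
\item If $d(R)\ge AR(\rho+1)$, then $[N,N]$ has depth at most $\rho+AR$.
\item If $d(R)\ge B(\rho+1)$ and $d(BR)\le B^\beta d(R)$, then $[N,N]$ has depth at most $\rho+BR$.
\end{enumerate}
\end{thm}

Thus large local growth forces the derived series of $P$ to descend slowly. By a classical inequality of P.~Hall \cite{Hall}, a slowly descending derived series in turn forces large local growth. Iterating these two implications produces the gap.

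The proof of Theorem~\ref{thm:tool} makes quantitative the arguments of \cite{BEW} and \cite{CRW2} cited above. In particular, the idea of applying Fitting's theorem to finitely many conjugates of an abelian normal subgroup comes from \cite{CRW2}. The new difficulty is that the bounds must be uniform in $\rho$.

\section{Preliminaries}

For the rest of the paper, fix $G\in\sclass$, a Cayley--Abels graph $X$ of degree $\Delta$, and a vertex $o$. The kernel of the action on $X$ is a compact normal subgroup. It is not all of $G$, because a topologically simple profinite group is finite. So the action is faithful, and the groups $U_n$ form a base of identity neighbourhoods. Each quotient $U_n/U_{n+1}$ embeds in a power of $\mathrm{Sym}(\Delta)$. Hence only primes $p\le\Delta$ divide the order of $U$, and at least one Sylow subgroup of $U$ is infinite.

We write $|g|=\dist(o,go)$, and $\nu$ for the depth. Clearly
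\begin{equation}\label{eq:shift}
gU_{n+|g|}\,g\inv\le U_n \qquad (g\in G,\ n\ge0).
\end{equation}
If $U'_n$ are the ball stabilisers in another Cayley--Abels graph, then (\ref{eq:shift}) gives $U_{Cn+C}\le U'_n$ for some constant $C$. This is the independence of $X$ mentioned in the introduction.

Commutators are defined by $[a,x]=axa\inv x\inv$, so that
\begin{gather}
[ab,x]=a[b,x]a\inv\,[a,x],\qquad [a\inv,x]=a\inv[a,x]\inv a, \label{eq:left}\\
[a,xy]=[a,x]\;x[a,y]x\inv. \label{eq:right}
\end{gather}
We write $\gamma_j(H)$ and $H^{(j)}$ for the terms of the closed lower central and derived series. Taking closures does not affect depths. We recall Fitting's theorem: a product of normal subgroups of nilpotency classes $c_1,\dots,c_k$ is nilpotent of class at most $c_1+\dots+c_k$.

Now fix an infinite Sylow pro-$p$ subgroup $P$ of $U$. \emph{In Sections~2 and~3, all constants, including those implied by $O(\cdot)$, depend only on $G$, $X$, $o$ and $P$ unless stated otherwise.} For compact subgroups $H,K$ of $G$, put
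\[ \delta(H,K)=\log_p|H:H\cap K|\in[0,\infty]. \]
Thus $d(n)=\delta(P,U_n)$. The function $\delta$ is invariant under simultaneous conjugation, increasing in $H$ and decreasing in $K$. It satisfies
\[ \delta(H,L)\le\delta(H,K)+\delta(K,L),\qquad \delta(H,K\cap L)\le\delta(H,K)+\delta(H,L). \]
We use these rules without comment. Let $\mcC$ be the commensurator of $P$ in $G$. For $g\in\mcC$ set
\[ \|g\|=\max\{\,|g|,\ \delta(P,gPg\inv),\ \delta(gPg\inv,P)\,\}. \]
This function is symmetric and subadditive, and it vanishes on $P$. For $H\le P$ closed, we have
\begin{equation}\label{eq:cost}
\delta(P,gHg\inv)\le\|g\|+\delta(P,H).
\end{equation}

Part (ii) of the next lemma is due to Reid \cite{Reid}; we include the short proof.

\begin{lem}\label{lem:sylow}
\begin{enumerate}[(i)]
\item We have $d(n)\ge n$ for all $n$.
\item The subgroup $\mcC$ is dense in $G$.
\item Each vertex $v$ equals $go$ for some $g\in\mcC$ with $\|g\|=O(\dist(o,v))$.
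\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $P$ is infinite, it contains an element $x$ of finite depth $\rho\ge n$. Take a geodesic from $o$ to a vertex at distance $\rho+1$ that is moved by $x$. Let $o'$ be its vertex at distance $\rho-n$ from $o$. Then $x$ fixes the ball of radius $n$ around $o'$, but not the ball of radius $n+1$. Hence a conjugate of $x$ has depth exactly $n$. By Sylow's theorem this conjugate is $U$-conjugate to an element of $P$, again of depth $n$. So $d(n+1)>d(n)$.

(ii) Let $g\in G$ and $n\ge0$, and put $m=n+|g|$. The group $g\inv(P\cap U_m)g$ is a Sylow subgroup of $g\inv U_mg\le U_n$. As $P\cap U_n$ is a Sylow subgroup of $U_n$, there is $u\in U_n$ such that $h=gu$ satisfies $h\inv(P\cap U_m)h\le P$. By maximality of Sylow subgroups, $h\inv(P\cap U_m)h=P\cap h\inv U_mh$, which is open in $P$. Hence $gU_n$ meets $\mcC$.

(iii) By (ii), we may choose for each neighbour $y$ of $o$ an element $t_y\in\mcC$ with $t_yo=y$. By induction on the distance, $v=go$ for a product $g$ of $\dist(o,v)$ elements $t_y$.
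\end{proof}

Given an integer $c\ge1$, a \textbf{$c$-frame} is a set $F$ of at most $c$ elements of $G$ such that
\begin{itemize}
\item $|a|\le c$ for all $a\in F$;
\item each neighbour of $o$ equals $ho$ for some word $h$ of length at most $c$ in $F^{\pm1}$.
\end{itemize}
By induction, each vertex $v$ is then $ho$ for a word $h$ of length at most $c\,\dist(o,v)$ in $F^{\pm1}$.

\begin{lem}\label{lem:frame}
Let $F$ be a $c$-frame and let $x\in U$. If $[a,x]\in U_{n+c^2}$ for all $a\in F$, then $x\in U_n$.
\end{lem}

\begin{proof}
Let $h$ be a word of length at most $c$ in $F^{\pm1}$. By (\ref{eq:left}), the commutator $[h,x]$ is a product of conjugates of elements $[a,x]^{\pm1}$, with $a\in F$, by initial subwords of $h$. So $[h,x]\in U_n$ by (\ref{eq:shift}).

Suppose that $x\in U_j$ with $j<n$, and that $ho$ is a neighbour of $o$. Both $[h,x]$ and $hxh\inv$ fix the ball of radius $j$ around $ho$ pointwise. Hence so does $x=[h,x]\inv hxh\inv$. As this holds for all neighbours, $x\in U_{j+1}$. The result follows by induction on $j$.
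\end{proof}

Simplicity enters through the following compactness argument, which is in the spirit of \cite[Proposition~2.5]{CM}.

\begin{lem}\label{lem:uniform}
There are $s_1,\dots,s_k\in\mcC$ and an integer $c$ such that the following hold for all $z,w\in U\smallsetminus U_1$.
\begin{enumerate}[(i)]
\item The set $F_z=\{s_1zs_1\inv,\dots,s_kzs_k\inv\}$ is a $c$-frame.
\item There is a $c$-frame all of whose elements have the form $hwh\inv$, with $h$ a word of length at most $c$ in $F_z^{\pm1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a pair $(z,w)$. The group $L$ generated by the $\mcC$-conjugates of $z$ is normalised by a dense subgroup. Its closure is therefore normal and non-trivial, so $L$ is dense. For the same reason, the group generated by the $L$-conjugates of $w$ is dense. Both groups are thus vertex-transitive. For each neighbour $y$ of $o$, choose a word in the generators of each group that sends $o$ to $y$.

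These words involve only finitely many elements of $\mcC$. Since vertex stabilisers are open, the same words work for all pairs close enough to $(z,w)$. The space $(U\smallsetminus U_1)^2$ is compact, so finitely many systems of words suffice for all pairs. Let $s_1,\dots,s_k$ be all the elements of $\mcC$ that occur in them, and take $c$ large enough.
\end{proof}

The integers $k$ and $c$ are fixed from now on.

\begin{lem}\label{lem:top}
Let $y\in P$ have finite depth $\rho$. Then there are $z\in U\smallsetminus U_1$ and $g_1,\dots,g_k\in\mcC$ with
\[ F_z=\{g_1yg_1\inv,\dots,g_kyg_k\inv\},\qquad |g_i|\le\rho+O(1),\qquad \|g_i\|=O(\rho+1). \]
\end{lem}

\begin{proof}
There is a vertex $v$ at distance $\rho$ from $o$ such that $y$ fixes $v$ and moves a neighbour of $v$. Write $v=go$ as in Lemma~\ref{lem:sylow}(iii). Take $z=g\inv yg$ and $g_i=s_ig\inv$.
\end{proof}

\section{Depths of commutator subgroups}

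This section is devoted to Theorem~\ref{thm:tool}. Both parts start from the same construction. From a normal subgroup that is abelian far below its own depth, we produce a subgroup $M$ that is large, nilpotent modulo a deep ball stabiliser, and almost normalised by a frame.

\begin{lem}\label{lem:M}
There is a constant $C_1$ with the following property. Let $N$ be a closed normal subgroup of $P$ of finite depth $\rho$, and put $\kappa=\rho+1$. Suppose that $[N,N]\le U_{\rho+m}$ with $m\ge C_1$. Then there are $z\in U\smallsetminus U_1$ and closed subgroups $M\trianglelefteq H\le P$ such that:
\begin{enumerate}[(i)]
\item $\delta(P,H)\le C_1\kappa$ and $\gamma_{k+1}(M)\le U_{m-C_1}$;
\item $\delta(M,aMa\inv)\le C_1\kappa$ for all $a\in F_z^{\pm1}$;
\item $k\,\delta(M,U_{n+c^2})\ge d(n)-C_1\kappa$ for all $n\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $y\in N$ of depth $\rho$, and take $z$ and $g_1,\dots,g_k$ from Lemma~\ref{lem:top}. Put $y_i=g_iyg_i\inv$ and $N_i=g_iNg_i\inv$, and define
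\[ H=P\cap\bigcap_i g_iPg_i\inv,\qquad M=(N_1\cap H)\cdots(N_k\cap H). \]
Then $\delta(P,H)=O(\kappa)$, and each $N_i\cap H$ is normal in $H$. By (\ref{eq:shift}) we have $[N_i,N_i]\le U_{m-C_1}$ if $C_1$ is large enough. So (i) follows from Fitting's theorem, applied in $H/(H\cap U_{m-C_1})$.

Now let
\[ K=H\cap\bigcap_{a\in F_z^{\pm1}}a\inv Ha. \]
Since $\|y_i\|\le2\|g_i\|$, inequality (\ref{eq:cost}) gives $\delta(P,K)=O(\kappa)$. Let $x\in K$ and $a=y_i^{\pm1}$. The commutator $[a,x]$ lies in $H$ by the definition of $K$. It also lies in $N_i$, because $a\in N_i$ and $x$ normalises $N_i$. Hence
\begin{equation}\label{eq:inM}
[a,x]\in M\qquad(x\in K,\ a\in F_z^{\pm1}).
\end{equation}
In particular $M\cap K\le a\inv Ma$ for all $a\in F_z^{\pm1}$. So $\delta(M,a\inv Ma)\le\delta(P,K)$, which proves (ii).

By (\ref{eq:inM}), the rule $x\mapsto([y_i,x])_i$ defines a map
\[ K\to\bigl(M/(M\cap U_{n+c^2})\bigr)^k. \]
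If $x$ and $x'$ have the same image, then (\ref{eq:right}) gives $[y_i,x\inv x']\in U_{n+c^2}$ for all $i$. Lemma~\ref{lem:frame} then gives $x\inv x'\in U_n$. Hence $\delta(K,U_n)\le k\,\delta(M,U_{n+c^2})$. Since $d(n)\le\delta(P,K)+\delta(K,U_n)$, we obtain (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tool}(i)]
Suppose that $[N,N]\le U_{\rho+m}$ with $m\ge C_1$; we must show that $m\le AR$. Take $z$ and $M$ from Lemma~\ref{lem:M}. We first show that a nearly central element of $M$ limits the growth.

\medskip\noindent
\textit{Claim. There is a constant $C_2\ge3c^2$ such that, if $w\in M$ has finite depth $\sigma$ and $[w,x]\in U_{n+\sigma+C_2}$ for all $x\in M$, then $d(n)\le C_2(\sigma+1)\kappa$.}
\medskip

The element $w$ fixes a vertex $v$ at distance $\sigma$ from $o$ and moves a neighbour of $v$. Write $v=ho$, where $h$ is a word of length at most $c\sigma$ in $F_z^{\pm1}$. Then $h\inv wh\in U\smallsetminus U_1$. By Lemma~\ref{lem:uniform}(ii), there is a $c$-frame $\{h_twh_t\inv\}_t$ in which each $h_t$ is a word of length at most $c(\sigma+1)$ in $F_z^{\pm1}$ and satisfies $|h_t|\le\sigma+c^2$. Set
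\[ M_0=M\cap\bigcap_t h_tMh_t\inv. \]
Lemma~\ref{lem:M}(ii) and the triangle inequality give $\delta(M,M_0)\le c^2(\sigma+1)C_1\kappa$. For $x\in M_0$, we have
\[ [h_twh_t\inv,x]\in h_tU_{n+\sigma+C_2}h_t\inv\le U_{n+2c^2} \]
for all $t$. So $M_0\le U_{n+c^2}$ by Lemma~\ref{lem:frame}. Thus $\delta(M,U_{n+c^2})\le c^2(\sigma+1)C_1\kappa$, and the claim follows from Lemma~\ref{lem:M}(iii).

Now put $\sigma_j=\nu(\gamma_j(M))$. We show by induction that $\sigma_j\le j(R+C_2)$ for $j\le k+1$, provided $A$ is large enough. Since $d(R)\ge AR\kappa>C_1\kappa$, Lemma~\ref{lem:M}(iii) gives $\sigma_1<R+c^2$. Assume the bound for some $j\le k$, and suppose that $\sigma_{j+1}\ge\sigma_j+R+C_2$. Apply the claim with $n=R$ to an element of $\gamma_j(M)$ of depth $\sigma_j$. This gives
\[ d(R)\le C_2\bigl(k(R+C_2)+1\bigr)\kappa<AR\kappa, \]
a contradiction. The induction is complete. By Lemma~\ref{lem:M}(i) we conclude that
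\[ m\le C_1+\sigma_{k+1}\le C_1+(k+1)(R+C_2)\le AR. \qedhere \]
\end{proof}

The factor $R$ in the hypothesis of part (i) comes from the length of the words $h_t$. It makes that statement useless when $d$ is at most quadratic. For part (ii) we argue differently. A nearly central element forces certain conjugates of $M$ to be in general position, so that their product is larger than $M$ by a definite factor.

\begin{lem}\label{lem:step}
There is an integer constant $C_3$ with the following property. Let $M\trianglelefteq H\le P$ be closed subgroups with $\lambda=\delta(P,H)$ finite. Let $\alpha\ge1$ and $\omega\ge C_3\alpha$ be integers. Suppose that $\gamma_{j+1}(M)\le U_\omega$, and that some $w\in M$ of depth at most $\alpha$ satisfies $[w,x]\in U_\omega$ for all $x\in M$. Then there are closed subgroups $M^+\trianglelefteq H^+\le P$ such that:
\begin{enumerate}[(i)]
\item $\delta(P,H^+)\le C_3(\lambda+\alpha)$;
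\item $\gamma_{kj+1}(M^+)\le U_{\omega-C_3\alpha}$;
\item $\delta(M^+,U_{n+C_3\alpha})\ge(1+\frac1k)\,\delta(M,U_n)-C_3(\lambda+\alpha)$ whenever $0\le n\le\omega-C_3\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:top} to $w$. We obtain $g_1,\dots,g_k\in\mcC$ and an integer $a=O(\alpha)$ such that $\|g_i\|\le a$ and the elements $w_i=g_iwg_i\inv$ form a $c$-frame. Define
\[ H^+=P\cap\bigcap_i g_iHg_i\inv,\qquad M_i=H^+\cap g_iMg_i\inv,\qquad M^+=M_1\cdots M_k. \]
Part (i) follows from (\ref{eq:cost}). Each $M_i$ is normal in $H^+$ and satisfies $\gamma_{j+1}(M_i)\le U_{\omega-a}$, so (ii) follows from Fitting's theorem.

For (iii), put $n'=n+a$ and $n''=n'+c^2+c$. We may take $C_3$ so large that $n''+a\le n+C_3\alpha$. The group $g_i\inv M_ig_i=M\cap g_i\inv H^+g_i$ has index at most $p^{a+\delta(P,H^+)}$ in $M$, by (\ref{eq:cost}). Moreover $g_i\inv U_{n'}g_i\le U_n$. Hence
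\begin{equation}\label{eq:mu}
\delta(M_i,U_{n'})\ge\mu,\qquad\text{where }\ \mu=\delta(M,U_n)-a-\delta(P,H^+).
\end{equation}

By (\ref{eq:right}), the set
\[ D_i=\{x\in M^+\mid[w_i,x]\in U_{n'+c^2}\} \]
is a closed subgroup. It contains $M_i$, because $\omega-a\ge n'+c^2$. It contains $M^+\cap U_{n''}$, because $|w_i|\le c$. Therefore
\[ \delta(M^+,D_i)\le\delta(M^+,U_{n''})-\delta(M_i,U_{n''})\le\delta(M^+,U_{n''})-\mu. \]
On the other hand $\bigcap_iD_i\le U_{n'}$ by Lemma~\ref{lem:frame}. Using (\ref{eq:mu}) once more, we find
\[ \mu\le\delta(M^+,U_{n'})\le\sum_i\delta(M^+,D_i)\le k\,\delta(M^+,U_{n''})-k\mu. \]
Thus $\delta(M^+,U_{n''})\ge(1+\frac1k)\mu$, which gives (iii) for $C_3$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tool}(ii)]
We apply Lemma~\ref{lem:step} a bounded number of times, on nested ranges of scales. Fix $T$ with $(1+\frac1k)^T\ge4k$. For $0\le t\le T$ put $j_t=k^{t+1}$, and define integers $L_t$ by
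\[ L_T=1,\qquad L_t=1+j_t(L_{t+1}+1). \]
Let $Q=\lfloor B^{1/(L_0+1)}\rfloor$. Implied constants below do not depend on $B$, $R$ or $N$, and we take $B$, hence $Q$, as large as needed.

Suppose for a contradiction that $[N,N]\le U_{\rho+BR}$, and put $\kappa=\rho+1$. For $t=0,\dots,T$ we construct closed subgroups $M_t\trianglelefteq H_t\le P$ and integers
\[ \alpha_t\ge R,\qquad \omega_t=Q^{L_t}\alpha_t\le BR/Q,\qquad 1\le E_t=O(\alpha_t), \]
with the following properties:
\begin{enumerate}[(a)]
\item $\delta(P,H_t)=O(\kappa+\alpha_t)$;
\item $\gamma_{j_t+1}(M_t)\le U_{\omega_t}$;
\item $\delta(M_t,U_{n+E_t})\ge\frac1k(1+\frac1k)^t\,d(n)-O(\kappa+\alpha_t)$ whenever $0\le n\le\omega_t-E_t$.
\end{enumerate}
For $t=0$ they hold with $\alpha_0=R$ and $E_0=c^2$, by Lemma~\ref{lem:M} with $m=BR$.

If $n\ge\sqrt Q\,\alpha_t$, then $d(n)\ge\sqrt Q\,\alpha_t$ by Lemma~\ref{lem:sylow}(i), and also $d(n)\ge d(R)\ge B\kappa$. So $\kappa+\alpha_t\le2d(n)/\sqrt Q$. For large $Q$, property (c) therefore implies
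\begin{equation}\label{eq:clean}
\delta(M_t,U_{n+E_t})\ge\frac1{2k}\Bigl(1+\frac1k\Bigr)^t d(n)\qquad\text{for }\ \sqrt Q\,\alpha_t\le n\le\omega_t-E_t.
\end{equation}

Assume that stage $t<T$ has been constructed. For $1\le i\le j_t+1$ put
\[ \sigma_i=\nu(\gamma_i(M_t)),\qquad \theta_i=Q^{1+(i-1)(L_{t+1}+1)}\alpha_t. \]
Inequality (\ref{eq:clean}) with $n=\lceil\sqrt Q\,\alpha_t\rceil$ gives $\sigma_1\le Q\alpha_t=\theta_1$. Property (b) gives $\sigma_{j_t+1}\ge\omega_t=\theta_{j_t+1}$. Hence there is $i\le j_t$ with $\sigma_i\le\theta_i$ and $\sigma_{i+1}\ge\theta_{i+1}$.

Put $\alpha_{t+1}=\theta_i$, so that $\omega_{t+1}=\theta_{i+1}/Q\le\omega_t$. Choose $w\in\gamma_i(M_t)$ of depth $\sigma_i$. Lemma~\ref{lem:step} applies to $M_t$, $H_t$ and $w$, with $j=j_t$, $\alpha=\alpha_{t+1}$ and $\omega=\theta_{i+1}$. Let $M_{t+1}$ and $H_{t+1}$ be the groups it provides, and set $E_{t+1}=E_t+C_3\alpha_{t+1}$. Then (a) follows from part (i) of the lemma. Property (b) follows from part (ii), since $\theta_{i+1}-C_3\alpha_{t+1}\ge\omega_{t+1}$. Property (c) follows from part (iii), applied with $n+E_t$ in place of $n$. This completes the construction.

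For $t=T$, inequality (\ref{eq:clean}) yields
\[ d(n+E_T)\ge2d(n)\qquad\text{for }\ \sqrt Q\,\alpha_T\le n\le Q\alpha_T-E_T. \]
Since $E_T=O(\alpha_T)$, this can be applied $\eta Q$ times in succession, for a constant $\eta>0$. Hence $d(BR)\ge2^{\eta Q}d(R)$. But $B<(Q+1)^{L_0+1}$, so $2^{\eta Q}>B^\beta$ once $B$ is large enough in terms of $\beta$. This contradicts the hypothesis.
\end{proof}

\section{Derived series}

We now feed Theorem~\ref{thm:tool} back into the growth of $P$. Hall's inequality \cite{Hall} states that $P^{(j)}\le\gamma_{2^j}(P)$. A finite $p$-group of class at least $2^j$ has order at least $p^{2^j}$. Therefore
\begin{equation}\label{eq:hall}
\nu(P^{(j)})<n\quad\Longrightarrow\quad d(n)\ge2^j.
\end{equation}
Note also that $\nu(P)=0$, by Lemma~\ref{lem:sylow}(i).

\begin{lem}\label{lem:fast}
If $d(n)\ge n^6$ for infinitely many $n$, then Theorem~\ref{thm:derived}(ii) holds.
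\end{lem}

\begin{proof}
Fix $A$ as in Theorem~\ref{thm:tool}(i), and let $N$ be a non-trivial closed normal subgroup of $P$. Suppose that $R$ and $n$ satisfy
\begin{equation}\label{eq:Rn}
d(R)\ge ARn\qquad\text{and}\qquad n\ge2(AR+\nu(N)+1).
\end{equation}
As long as $\nu(N^{(j)})<n$, Theorem~\ref{thm:tool}(i) gives $\nu(N^{(j+1)})\le\nu(N^{(j)})+AR$. Hence $\nu(N^{(j)})<n$ for
\[ j=\left\lfloor\frac{n-1-\nu(N)}{AR}\right\rfloor\ge\frac n{2AR}. \]
So $N/(N\cap U_n)$ has derived length at least $n/(2AR)$. Taking $N=P$ and using (\ref{eq:hall}), we also get $\log d(n)\ge n/(2AR)$. We use this three times.

First let $R$ be large with $d(R)\ge R^6$. For $R^2\le n\le R^4$, condition (\ref{eq:Rn}) holds with $N=P$, so
\[ \log d(n)\ge\sqrt n/(2A)\ge n^{1/3}. \]
In particular $d(R^2)\ge(R^2)^6$, and the argument can be repeated with $R^2$ in place of $R$. Thus $\log d(n)\ge n^{1/3}$ for all large $n$.

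Next, given a large $n$, take $R=\lceil(2\log n)^3\rceil$. Then $d(R)\ge n^2$, so (\ref{eq:Rn}) holds with $N=P$. Hence $\log d(n)\ge n/(\log n)^4$ for all large $n$.

Finally take $R=\lceil\log n\,(\log\log n)^5\rceil$. By the previous step $d(R)\ge n^2$ for large $n$, so (\ref{eq:Rn}) holds for any given $N$ once $n$ is large. Since $2AR\le(\log n)^{1+\eps}$ for large $n$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:slow}
Suppose that $d(n)<n^6$ for all large $n$. Then Theorem~\ref{thm:derived}(i) holds. Moreover, for each $\beta\ge4$ and each sufficiently large integer $B$, there is $K$ such that the set $\{i\mid d(B^i)\ge KB^i\}$ has upper density at most $3/\beta$.
\end{lem}

\begin{proof}
Put $\rho_j=\nu(P^{(j)})$. We begin with the bound on $d$. Take $B\ge2$ as in Theorem~\ref{thm:tool}(ii) for $\beta=7$, and suppose that
\begin{equation}\label{eq:spike}
d(R)\ge14B^2R\log R
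\end{equation}
for arbitrarily large $R$. If such an $R\ge B$ satisfies $d(BR)>B^7d(R)$, then $BR$ also satisfies (\ref{eq:spike}). This cannot be repeated indefinitely, since $d(n)<n^6$ for large $n$. So there are arbitrarily large $R$ satisfying both (\ref{eq:spike}) and $d(BR)\le B^7d(R)$.

For such an $R$, let $J=\lceil13\log R\rceil$. If $R$ is large, then $JBR+1\le14BR\log R\le R^2$. By Theorem~\ref{thm:tool}(ii) and induction, $\rho_j\le jBR$ for all $j\le J$. Hence $\rho_J<R^2$, and (\ref{eq:hall}) gives $d(R^2)\ge R^{13}$, a contradiction. Thus $d(n)=O(n\log n)$. By (\ref{eq:hall}), the derived length of $P/(P\cap U_n)$ is $O(\log n)$.

Now fix $\beta\ge4$, and let $B\ge2$ be as in Theorem~\ref{thm:tool}(ii). Call an integer $i\ge0$ \emph{good} if $d(B^{i+1})\le B^\beta d(B^i)$. The function $d$ is increasing, $d(1)\ge1$, and $d(B^I)\le B^{2I}$ for large $I$. So, for large $I$, all but at most $2I/\beta$ of the integers $0\le i<I$ are good.

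Let $N$ be a non-trivial closed normal subgroup of $P$. Suppose that $i\ge1$ is good and $\nu(N^{(j)})<B^{i-1}$. Since $d(B^i)\ge B^i$, Theorem~\ref{thm:tool}(ii) applies with $R=B^i$ and gives $\nu(N^{(j+1)})<B^{i+2}$. Among the good integers $i<I$ with $B^{i-1}>\nu(N)$, we can choose at least $I/6-C$ that differ pairwise by at least $3$, where $C$ does not depend on $I$. Using them in turn, we find $j\ge I/6-C$ with $\nu(N^{(j)})<B^{I+1}$. This gives the logarithmic lower bound in Theorem~\ref{thm:derived}(i).

For the last assertion, let $D\ge12\beta B\log B$ be an integer and put $K=B(D+1)$. Suppose that $i$ is good and that $R=B^i$ satisfies $d(R)\ge KR$. Then $\rho_{j+1}\le\rho_j+BR$ whenever $\rho_j\le DR$, by Theorem~\ref{thm:tool}(ii). As $\rho_0=0$ and $\rho_j\to\infty$, the interval $(DB^{i-1},DB^i]$ contains at least $D/(4B)$ of the terms $\rho_j$.

These intervals are disjoint for distinct $i$. By (\ref{eq:hall}), for large $I$ there are at most $3I\log B$ indices $j\ge1$ with $\rho_j\le DB^I$. So the number of good $i<I$ with $d(B^i)\ge KB^i$ is at most $12IB\log B/D\le I/\beta$. Adding the integers that are not good gives the result.
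\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derived}]
The two alternatives are incompatible. One of them holds by Lemmas~\ref{lem:fast} and~\ref{lem:slow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Write $d_p$ for the function $d$ attached to a Sylow pro-$p$ subgroup of $U$. Then
\[ f(n)=\sum_{p\le\Delta}d_p(n)\log p, \]
and $d_p$ is bounded when the Sylow subgroup is finite. Some Sylow subgroup is infinite, so $f(n)\ge n$ by Lemma~\ref{lem:sylow}(i).

If some infinite Sylow subgroup satisfies Theorem~\ref{thm:derived}(ii), then (ii) holds. Otherwise $f(n)=O(n\log n)$. In that case apply Lemma~\ref{lem:slow} to each infinite Sylow subgroup, with $\beta=4\Delta$ and a common value of $B$. The exceptional sets have a union of upper density at most $3/4$. Hence $f(B^i)=O(B^i)$ along an infinite set of integers $i$, and (i) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
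By the preceding proof, some Sylow pro-$p$ subgroup $P$ satisfies Theorem~\ref{thm:derived}(ii). The group $P/(P\cap U_n)$ embeds in the product of the groups induced by $P$ on its orbits in the ball of radius $n$. One of these groups has the same derived length $j$ as $P/(P\cap U_n)$. A transitive $p$-group of derived length $j$ has degree at least $p^j$.
\end{proof}

\end{document}
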